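\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mysection}[1]{\section{#1}\setcounter{equation}{0}}
\newcommand{\bR}{\mathbb R}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title[Super-critical quasi-geostrophic type equations]{Finite time blow-up for super-critical dissipative quasi-geostrophic type equations in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We change the velocity law of the dissipative quasi-geostrophic equation in $\bR^2$ inside an arbitrarily narrow cone of frequencies. The velocity is still a divergence free, odd singular integral of the temperature, so the critical equation remains globally well-posed. We prove that for every super-critical exponent, smooth compactly supported data can blow up in finite time, with no force and no boundary. Hence the critical exponent in the regularity theory of this class of equations is sharp.
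\end{abstract}

\maketitle

\mysection{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\theta_t+u\cdot\nabla\theta+\nu\Lambda^\gamma\theta=0\quad&\text{on }\bR^2\times(0,\infty),\\
\theta(0,x)=\theta_0(x),& x\in\bR^2,
\end{array}\right.
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$, $\nu\ge0$, $\gamma\in(0,2]$, and
\begin{equation}\label{law}
u=\big(-\mathcal R_2\,m(D)\theta,\ \mathcal R_1\,m(D)\theta\big),\qquad \mathcal R_j=\partial_j\Lambda^{-1}.
\end{equation}
We call the symbol $m$ \emph{admissible} if it is real, even, homogeneous of degree zero and smooth away from the origin. We are interested in the breakdown of smooth solutions when $\gamma<1$.

The choice $m\equiv1$ gives the surface quasi-geostrophic equation, a geophysical model and a two-dimensional analogue of the 3D equations of fluids \cite{CMT}. Every admissible law shares its scaling, its incompressibility and its $L^p$ maximum principles. The nonlinearity also conserves the Hamiltonian $\int\theta\,\Lambda^{-1}m(D)\theta$.

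For the quasi-geostrophic equation, global regularity in the sub-critical case $\gamma>1$ is classical \cite{CW}. The critical case $\gamma=1$ was settled by Kiselev, Nazarov and Volberg \cite{KNV} and by Caffarelli and Vasseur \cite{CV}. Dong and Du \cite{DD} carried the method of \cite{KNV} to the whole space with $H^1$ data, and \cite{CoVi} contains another proof. These arguments use the law only through the fact that $u$ is a divergence free singular integral of $\theta$. The theorem of \cite{CV} is stated in that generality.

In the super-critical case $\gamma<1$, regularity for large data is known after a waiting time \cite{Si}, or when $1-\gamma$ is small in terms of the data \cite{CZV}. It also survives a logarithmic weakening of the critical dissipation \cite{DKSV}. The examples of singularities that we know of belong to other settings.
\begin{itemize}
\item The fractal Burgers equation blows up for every $\gamma<1$ \cite{ADV,DDL,KNS}, but its flow is compressible.
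\item A prescribed divergence free drift can destroy continuity \cite{SVZ}.
\item Without dissipation, blow-up is known for a law with variable coefficients \cite{Tao}, for smoother laws on a half-plane \cite{KRYZ,Zl}, and for the porous media equation \cite{Zh}.
\end{itemize}
To our knowledge, the following question has not been answered.

\smallskip
\noindent{\em Is $\gamma=1$ the true threshold for the class \eqref{eq}--\eqref{law}? That is, can smooth solutions blow up for every $\gamma<1$?}
\smallskip

We show that they can (Theorem \ref{main}). Moreover, $m$ may be taken equal to $1$ outside an arbitrarily narrow cone, with an arbitrarily small negative part inside it. The case $m\equiv1$ itself is not settled here.

The proof starts from the stationary inviscid solution $\sgn(x_1x_2)$, the cross of Bahouri and Chemin \cite{BC} which also underlies \cite{KS}. For $m\equiv1$, the fluid runs toward the origin along two arms of the cross and away from it along the other two. For our symbol it runs outward along all four arms, and enters between them. We smooth the cross and show that the smoothed part is carried away from the origin in finite time. The main difficulty is that near the origin this part is never a small perturbation. We control it by a weighted estimate which allows perturbations of full amplitude (Proposition \ref{core}). The dissipation is handled by separating a smooth part of the solution near the one particle which reaches the origin at the final time.

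Three ingredients come from earlier work. The monotonicity of first moments in a quadrant is from \cite{ISG}. Confinement by symmetrization of the kernel is from \cite{Ma,ISG}. Singular weights in self-similar variables are used as in \cite{El,CH}.

The theorem is stated in Section \ref{secmain}, after the known well-posedness results. Section \ref{secweight} contains the weighted estimates near the cross. The proof is completed in Section \ref{secproof}.

\mysection{Main Theorem}\label{secmain}

We write $H^\infty=\bigcap_kH^k(\bR^2)$. The local theory is the usual energy method, which does not depend on the particular admissible symbol (see, e.g., \cite{CMT}).

\begin{proposition}\label{lwp}
Let $m$ be admissible, $\nu\ge0$ and $\theta_0\in H^\infty$. Then \eqref{eq}--\eqref{law} has a unique maximal solution $\theta\in C([0,T_*);H^\infty)$. If $T_*<\infty$, then $\int_0^{T_*}\|\nabla\theta\|_{L^\infty}dt=\infty$.
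\end{proposition}

Let $\gamma=1$. By \cite[Theorem 3 and Appendix B]{CV}, if $u$ is divergence free and its components are singular integrals of $\theta$, then solutions obeying the level set energy inequalities are bounded in $C^{1,\alpha}$ for positive times. This gives the following result.

\begin{proposition}\label{crit}
If $m$ is admissible, $\nu>0$ and $\gamma=1$, then $T_*=\infty$ for every $\theta_0\in H^\infty$.
\end{proposition}

Our result is that Proposition \ref{crit} fails for every smaller exponent.

\begin{theorem}\label{main}
For every $\epsilon_0>0$ there are an admissible symbol $m$ with
$$
-\epsilon_0\le m\le1,\qquad m(\xi)=1\quad\text{for }|\xi_1|\ge\epsilon_0|\xi_2|,
$$
and a function $\theta_0\in C_c^\infty(\bR^2)$ with the following property. For every $\gamma\in(0,1)$ there is $\nu_0>0$ such that the solution of \eqref{eq}--\eqref{law} has $T_*\le1$ whenever $0\le\nu\le\nu_0$.
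\end{theorem}

\begin{remark}
The function $\nu^{-1}\theta(t/\nu,x)$ solves \eqref{eq} with viscosity one. So for $\nu=1$ and each $\gamma\in(0,1)$, the solution with data $A\theta_0$ blows up for all large $A$. The symbol and the profile $\theta_0$ do not depend on $\gamma$.
\end{remark}

\begin{remark}
As $\epsilon_0\to0$, the symbols tend to $1$ in $L^p(S^1)$ for all $p<\infty$. A proof of super-critical regularity for $m\equiv1$ would have to use a property which these laws lack, such as isotropy or positivity of the Hamiltonian. Our argument does need the negative part of $m$. If $m\ge0$, then $U_1\le0$ in \eqref{U} below, and the horizontal arms of the cross flow inward.
\end{remark}

\mysection{Weighted estimates near the cross}\label{secweight}

Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $(-\infty,1/2]$ and $\zeta=0$ on $[1,\infty)$. We take
$$
m(\xi)=1-(1+\delta)\,\zeta\Big(\frac{|\xi_1|}{\epsilon|\xi_2|}\Big).
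$$
First $\epsilon<\epsilon_0$ is chosen small, and then $\delta<\epsilon$ is chosen small in terms of $\epsilon$. Until the end of the proof of Proposition \ref{core}, the constants $c,C$ are absolute and $c_\epsilon,C_\epsilon$ depend only on $\epsilon$.

With $\nabla^\perp=(-\partial_2,\partial_1)$, the law \eqref{law} reads
$$
u=\nabla^\perp G*\theta,\qquad G(z)=\frac{a(z)}{2\pi|z|},\qquad a(z)=m(z_2,z_1).
$$
The derivatives $z_i\partial_ia$ are bounded uniformly in $\epsilon$ and supported where $\epsilon/2\le|z_2/z_1|\le\epsilon$. The same holds for higher derivatives of this type. Hence
\begin{equation}\label{lines}
\int_\bR\big(|z_2\partial_2G|+|z_2\partial_2D|\big)\,dz_1\le C,\qquad D:=z_2\partial_2G-z_1\partial_1G.
\end{equation}

Let $Q=(0,\infty)^2$, $\bar y=(y_1,-y_2)$ and $y^*=-\bar y$. For a bounded function $\rho$ on $Q$, let $u[\rho]$ be the velocity generated by its extension which is odd in each variable. Thus $u[\rho]=\nabla^\perp\int_QG_Q(\cdot,y)\rho(y)\,dy$, where
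$$
G_Q(x,y)=G(x-y)-G(x-\bar y)-G(x-y^*)+G(x+y).
$$
We have $|\nabla_xG_Q|\le C_\epsilon|x||y|^{-3}$ for $|y|\ge2|x|$. Also
\begin{equation}\label{L2}
\|u[\rho]\|_{L^2(Q)}\le\|\rho\|_{L^2(Q)},\qquad \|u[\rho]\|_{L^2(Q\cap B_R)}\le C_\epsilon R\|\rho\|_{L^\infty}.
\end{equation}
For $x\in Q$ we use polar coordinates $(r,\alpha)$ and write
$$
q=x_2/x_1,\qquad \ell=1+|\log q|.
$$

Let $U=u[1]$ be the velocity of the cross. To compute its stream function $\psi$, integrate $\sgn(y_1y_2)$ along the two lines through $x$ with directions $\phi$ and $\pi-\phi$. The two integrals add up to $4\min(x_1/\cos\phi,x_2/\sin\phi)$. Therefore
$$
\psi=rg(\alpha)=\frac2\pi\int_0^{\pi/2}a(\phi)\min\Big(\frac{x_1}{\cos\phi},\frac{x_2}{\sin\phi}\Big)d\phi,
$$
\begin{equation}\label{U}
U_1=-\frac2\pi\int_\alpha^{\pi/2}\frac{a(\phi)}{\sin\phi}\,d\phi,\qquad U_2=\frac2\pi\int_0^\alpha\frac{a(\phi)}{\cos\phi}\,d\phi.
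\end{equation}
The radial and angular components of $U$ are $U_r=-g'$ and $g$. Set
$$
L=\log\frac1\epsilon,\qquad q_0=e^{-L/\delta},\qquad q_+=q_0^{0.99},\qquad q_-=q_0^{1.01},
$$
$$
P_1=\frac1\pi\arsinh\frac1q,\qquad P_2=\frac1\pi\arsinh q.
$$
By \eqref{U} we have $|U|\le C\ell$ and $U_2\ge2P_2-2\epsilon$ in $Q$, and $-U_1=2P_1$ for $q\ge\epsilon$. For $q\le\epsilon/2$,
$$
U_1=-\frac2\pi\delta\log\frac q{q_0}+O(1),\qquad U_2=-\frac2\pi\delta\arsinh q\le-\frac{\delta q}2 .
$$
In particular,
\begin{equation}\label{signs}
U_1\ge\frac{\delta|\log q|}{200}\ge\frac L{200}\quad(q\le q_-),\qquad
U_1\le-\frac L{200}\quad(q_+\le q\le\epsilon/2).
\end{equation}
So the flow is outward near both axes, with $U_r\ge c\delta\ell$ there.

\begin{lemma}\label{flow}
The field $U+x$ has exactly one zero $x_*$ in $Q$. Every trajectory of this field in $Q$ tends to $x_*$ in backward time. The matrix $\nabla U(x_*)$ is nilpotent.
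\end{lemma}

\begin{proof}
We have $g/\sin\alpha=-U_1+U_2/q$, and the derivative of this function in $\alpha$ is $-U_2/\sin^2\alpha$. So it is increasing for $q\le\epsilon/2$. It is negative for small $q$ and positive for $q\ge\epsilon/8$. Hence $g$ has one zero $\alpha_*$ in $(0,\pi/2)$, and $g'(\alpha_*)>0$.

In backward time, trajectories satisfy $\dot\alpha=-g(\alpha)/r$ and $\dot r=-r+g'(\alpha)$. Thus $\alpha$ moves toward $\alpha_*$ and $r$ stays bounded. Since $\dot\psi=-\psi$, a trajectory off the ray $\alpha=\alpha_*$ does not reach the origin. It follows that $\alpha\to\alpha_*$ and $r\to g'(\alpha_*)$, and the same is clear on the ray. Finally, $\nabla U$ has zero trace and annihilates $x$.
\end{proof}

A solution of the form $1-\rho$ on $Q$ has velocity $U-u[\rho]$. For a vector field $V$, put
$$
N(\rho;V)=\int_Q\rho\,u[\rho]\cdot V\,dx.
$$
The next proposition gives a function which increases on average along the motion of $\rho$, even where $\rho$ equals one.

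\begin{proposition}\label{core}
There are constants $c_*,R_*>0$, a Lipschitz function $W$ on $\overline Q$, and functions $E,H\ge0$ with the following properties. For $r\ge R_*$, the function $H$ vanishes and $W$ equals a function $W_\infty\in C^\infty(\overline Q\setminus\{0\})$ which is homogeneous of degree one. Moreover,
$$
U\cdot\nabla W\ge E+c_*\ell-H,\qquad\int_QH\,dx\le\frac{c_*}{100},
$$
and $N(\rho;\nabla W)\le\int_Q\rho E\,dx$ whenever $0\le\rho\le1$ and $\int_Q\rho\,dx\le1$.
\end{proposition}

\begin{proof}
We take $W=\lambda_1W_1+bW_2$, with $W_1$, $W_2$ and $b$ defined below. The parameters are
$$
\lambda=q_0^{1.02},\qquad\lambda_1=q_0^{1.03},\qquad R_0=q_0^{-0.4},\qquad R_1=q_0^{-0.1}.
$$
As $\delta\to0$, any positive power of $q_0$ is negligible compared with $c_\epsilon$ times any power of $\delta$.

\emph{Step 1: the weight $W_1=x_2-x_1$.}
The kernel of $-u_1[\rho]$ is $\partial_{x_2}G_Q$. Its part $\partial_{x_2}[G(x-y)-G(x-y^*)]$ is antisymmetric in $(x,y)$, and so does not contribute to $N(\rho;-e_1)$. If $a\equiv1$, the remaining part is
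$$
\frac{x_2+y_2}{2\pi}\big(|x-\bar y|^{-3}-|x+y|^{-3}\big)\ge0,
$$
and its integral in $y\in Q$ is $P_1(x)$. So for $a\equiv1$ we have $N(\rho;-e_1)\le\int\rho P_1$. In the same way, $N(\rho;e_2)\le\int\rho P_2$.

Now return to our kernel. The multiplier of $u_2$ changes by at most $2\epsilon$, so $N(\rho;e_2)\le\int\rho(P_2+2\epsilon)$. Let $q_1$ be a small absolute constant, let $\epsilon<q_1$, and put $S=\{q\ge q_1\}$. For $x,y\in S$ we have $a(x-\bar y)=a(x+y)=1$. Hence the bound for $N(\cdot\,;-e_1)$ remains true for $\rho1_S$. Treating the other terms by \eqref{L2} and Young's inequality, we get $N(\rho;\nabla W_1)\le\int\rho E_1$, where
$$
E_1=P_2+2\epsilon+\big(P_1+\tfrac1{100}\big)1_S+101\cdot1_{Q\setminus S}.
$$
On $S$ we have $U\cdot\nabla W_1-E_1\ge P_1+P_2-\frac1{100}-4\epsilon\ge c\ell$. For $q_+\le q\le q_1$ we have $-U_1\ge103$ if $q_1$ and $\epsilon$ are small, and $\ell\le2L/\delta$. Thus
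\begin{equation}\label{W1}
U\cdot\nabla W_1-E_1\ge\frac{c\delta}L\,\ell\quad(q\ge q_+),\qquad U\cdot\nabla W_1-E_1\ge-C\ell\quad(q\le q_+).
\end{equation}

\emph{Step 2: the weight $bW_2$.}
This weight takes care of the sector $q\le q_+$. Let $A=A(\epsilon)$ be large. Choose a smooth function $w\ge0$ on $[0,\pi/2]$ such that $w'\ge Aw$, $w=0$ for $q\le\epsilon/4$, and $w\ge A$ for $q\ge\epsilon/2$. Put
$$
W_2=\lambda x_1-x_2+rw(\alpha).
$$
Let $n(x)$ be smooth, positive and homogeneous of degree one on $\overline Q\setminus\{0\}$, with $n=x_1$ for $q\le1$ and $n=r$ for $q\ge2$. Let $b_0$ be smooth, with $b_0(t)=t^{10}$ for $t\le1/2$, $b_0(t)=1$ for $t\ge1$, and $0\le tb_0'\le20b_0$. Put $b=b_0(n/R_0)$. Then
$$
U\cdot\nabla(bW_2)=b\Big(U\cdot\nabla W_2+p\,W_2\frac{U\cdot\nabla n}n\Big)\quad\text{with }0\le p\le20.
$$
The term $rw$ contributes $gw'+w(U_r+pr\,U\cdot\nabla n/n)$ to the bracket. This is at least $c_\epsilon w\ell$. Indeed, $U_r\ge c\ell$ near the vertical axis, while $g\ge c_\epsilon$ in the rest of $\{q\ge\epsilon/8\}$. The term $\lambda x_1-x_2$ contributes at least $-C\ell$. For $q\le\epsilon/2$ it contributes exactly $\lambda U_1-U_2+p(\lambda-q)U_1$. Therefore
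\begin{equation}\label{linear}
U\cdot\nabla(bW_2)\ \ge\
\begin{cases}
b\ell,& q\ge\epsilon/2,\\
c_\epsilon\delta b,&\epsilon/8\le q\le\epsilon/2,\\
b(\lambda U_1-U_2)+(\lambda x_1-x_2)U_1\partial_1b,&q\le\epsilon/8.
\end{cases}
\end{equation}

\emph{Step 3: the quadratic term.}
Let $V=\nabla(bW_2)$. We claim that $N(\rho;V)\le\int\rho E_2$, where $E_2=C_\epsilon b$ for $r\le R_1$, and for $r>R_1$
\begin{equation}\label{E2}
E_2=\begin{cases}
C(x_2\partial_1b+\lambda b)+C_\epsilon b\,(q+\lambda)/r,&q\le\epsilon/8,\\
C_\epsilon b\big(1/r+\min(1,x_1^{-2})\big),&q>\epsilon/8.
\end{cases}
\end{equation}
We have $|V|+r|\nabla V|\le C_\epsilon b$, and $|V_1|\le Cb(q+\lambda)$ for $q\le\epsilon/8$. The assumptions on $\rho$ give
\begin{equation}\label{mass}
\int_{|x-y|\le r}\frac{\rho(y)}{|x-y|}\,dy\le C\min(1,r).
\end{equation}

Call $x,y$ neighbors if $|x-y|\le(|x|+|y|)/100$. Call such a pair low if $x_2+y_2\le x_1+y_1$, and high otherwise. Define the singular part of $G_Q$ to be
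$$
G^\flat=G(x-y)-G(x-\bar y)
$$
for low pairs, $G(x-y)-G(x-y^*)$ for high pairs, and zero for all other pairs. The rest of the kernel produces a velocity of size at most $C_\epsilon\min(1,r^{-2})$. For $q\le\epsilon/8$ its second component has an extra factor $q$, because the terms involved are odd in $x_2$. These contributions are covered by $E_2$.

In the singular part we symmetrize in $(x,y)$. We then assume $y_2\le x_2$ for low pairs and $y_1\le x_1$ for high pairs, and integrate in $y$ first.

Suppose that $q(x)>\epsilon/8$. The direct term is $(V(x)-V(y))\cdot\nabla^\perp G(x-y)$, which is at most $C_\epsilon b/(r|x-y|)$. So \eqref{mass} applies. For low pairs the reflected term is at most $C_\epsilon b/r^2$. For high pairs it contributes at most
$$
C_\epsilon b\int_{y_1\le x_1}\frac{\rho(y)}{|x-y^*|^2}\,dy\le C_\epsilon b\min(1,x_1^{-2}).
$$

Suppose that $q(x)\le\epsilon/8$. Then the pair is low, and at both points $b=b(x_1)$ and $bW_2=b\cdot(\lambda x_1-x_2)$. The symmetrized kernel coming from $-x_2b$ is
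$$
\big(x_2b'(x_1)\partial_{x_2}+y_2b'(y_1)\partial_{y_2}\big)G^\flat-\big(b(x_1)-b(y_1)\big)\partial_{x_1}G^\flat .
$$
We use Taylor's formula, together with $|b''|\le Cb/r^2$ and $|\partial_{x_1}G^\flat|\le C_\epsilon x_2|x-y|^{-3}$. The kernel then equals
$$
b'(x_1)\big(D(x-y)-D(x-\bar y)\big)+O\Big(\frac{C_\epsilon\,b\,x_2}{r^2|x-y|}\Big).
$$
The error is handled by \eqref{mass}. By \eqref{lines},
$$
\int_{y_2\le x_2}|D(x-y)-D(x-\bar y)|\,dy\le C\int_0^{x_2}\log\frac{x_2+y_2}{x_2-y_2}\,dy_2\le Cx_2 .
$$
For the part $\lambda x_1b$, the direct term is at most $C_\epsilon\lambda b/(r|x-y|)$. By \eqref{lines} again, the reflected term contributes at most
$$
C\lambda b\int_{y_2\le x_2}|\partial_2G(x-\bar y)|\,dy\le C\lambda b.
$$
This proves the claim.

\emph{Step 4: comparison.}
Let $J=U\cdot\nabla(bW_2)-E_2$. We use \eqref{signs}, \eqref{linear} and \eqref{E2}. The constant $C$ in \eqref{E2} is absolute, so we may assume that $L$ is much larger than $C$.
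\begin{itemize}
\item If $r\le R_1$, then $b\le Cq_0^3$ and $J\ge-C_\epsilon q_0^3\ell$.
\item If $r>R_1$ and $q>\epsilon/8$, then $J\ge0$. Indeed, either $x_1\ge\sqrt r$ and $E_2\le C_\epsilon b/R_1$, or $q\ge\epsilon/2$ and $\ell\ge c/\delta$.
\item If $r>R_1$ and $q_+\le q\le\epsilon/8$, then $J\ge0$. The last term in \eqref{linear} is at least $Lx_2\partial_1b/400$, and $-bU_2\ge b\delta q/2$ absorbs all other terms.
\item If $x_1\ge R_0$ and $q\le q_+$, then $b=1$, $\partial_1b=0$ and $J\ge c\lambda\delta\ell$. For $q\ge q_-$ this follows from $-U_2\ge\delta q/2$. For $q\le q_-$ we use in addition the lower bound for $\lambda U_1$.
\item On $\Sigma=\{x_1\le R_0,\ q\le q_+\}$ we have $J\ge-C_\epsilon q_+\ell$.
\end{itemize}
Put $E=\lambda_1E_1+E_2$. Combining these bounds with \eqref{W1}, we obtain the required inequality with
$$
c_*=c\lambda_1\delta/L,\qquad H=C_\epsilon q_+\ell\,1_\Sigma .
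$$
Finally, $\int H\le C_\epsilon\delta^{-1}q_+^2R_0^2=C_\epsilon\delta^{-1}q_0^{1.18}\le c_*/100$ when $\delta$ is small.
\end{proof}

From now on $\epsilon$ and $\delta$ are fixed, and all constants may depend on them. We next extend $W$ to a weight for the flow in self-similar variables.

\begin{proposition}\label{weight}
Let $B\subset Q$ be a compact neighborhood of $x_*$. For every small $\eta>0$ there is a Lipschitz function $F_0$ on $\overline Q$ such that
\begin{equation}\label{static}
\int_Q\rho\,(U+x-u[\rho])\cdot\nabla F_0\le-10\int_Q\rho F_0+C\int_B\rho+3\eta
\end{equation}
whenever $0\le\rho\le1$ and $\int_Q\rho F_0\le\eta$. Moreover, $F_0+|\nabla F_0|\le C(1+r)^{-5}$, and $F_0\ge c_R>0$ for $r\le R$. The constants do not depend on $\eta$.
\end{proposition}

\begin{proof}
Note that $U\cdot\nabla W_\infty\ge c_*\ell$. Choose $r_0$ with $|W_\infty|\le c_*/2$ for $r\le2r_0$. Let $\omega(r)$ be smooth, with $\omega=0$ for $r\le r_0/2$, $\omega'>0$ for $r>r_0/2$, and $\omega=\log r$ for large $r$. Put
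$$
\mathcal V=\zeta(r/2r_0)W_\infty+A\omega(r).
$$
The flow is outward near the axes, and $U_r$ is bounded below. So for large $A$ there is a compact set $\mathcal K\subset Q$ outside which $(U+x)\cdot\nabla\mathcal V\ge c_*/2$. Outside $\mathcal K$ we also have $(U+x)\cdot\nabla\mathcal V\ge c_R\ell$ for $r\le R$.

Let $k=100/c_*$. Let $\Psi$ be smooth and positive, with $-\Psi'\ge k\Psi/2$, $\Psi(t)=1-kt$ near $t=0$, and $\Psi(t)=Ce^{-kt}$ for large $t$.

By Lemma \ref{flow}, each point of $\mathcal K$ outside the interior of $B$ lies in a flow box which starts in the interior of $B$. In such a box, take $e^{-26t}$, where $t$ is the flow time. Multiply it by a transversal cutoff, and by a cutoff in $t$ which is nonincreasing outside $B$. Add a large multiple of finitely many of these functions to $\Psi(\mathcal V)$. We get a function $F_\infty$ such that, outside $B$,
\begin{equation}\label{lyap}
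(U+x)\cdot\nabla F_\infty\le-20F_\infty-c_R\ell\,1_{r\le R}\qquad\text{for each }R.
\end{equation}
Near the origin, $F_\infty=1-kW_\infty$. Define
$$
W_\eta(x)=\sqrt{2\eta}\,W\big(x/\sqrt{2\eta}\big),\qquad F_0=F_\infty+k(W_\infty-W_\eta).
$$
Fix a small $r_1$, independent of $\eta$. For small $\eta$ we then have $F_0=F_\infty$ for $r\ge r_1/4$, while for $r\le r_1$
$$
F_0=1-kW_\eta\in[\tfrac12,\tfrac32],\qquad|x\cdot\nabla W_\eta|\le c_*/4.
$$

Let $\chi_1=\zeta(r/r_1)$ and $\chi_2=\zeta(r/R)$. We split $\nabla F_0$ by the factors $1-\chi_2$, $\chi_2-\chi_1^2$ and $\chi_1^2$. Below, $o(1)$ refers to $\eta\to0$ and is uniform in $\rho$. The mass of $\rho$ in any fixed ball is $O(\eta)$. Hence $\int\rho(1+|y|)^{-3}dy=o(1)$, and $\int_{|y|\le2R}\rho|x-y|^{-1}dy=o(1)$.

For large $r$ we have $|\nabla F_0|\le CF_0/r$. The part of the kernel at distances below one is bounded on $L^2$, and the rest produces a velocity $O(\log r)$. So we can fix $R$ such that
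$$
|N(\rho;(1-\chi_2)\nabla F_0)|\le CR^{-1}\log R\int\rho F_0\le\int\rho F_0 .
$$

The field $V=(\chi_2-\chi_1^2)\nabla F_0$ is Lipschitz and supported in $r_1/2\le r\le R$. We argue as in Step 3 above. Sources with $|y|\ge2R$ contribute $o(\eta)$, and so do the symmetrized direct term and the term $G(x+y)$. The term with $\bar y$ contributes at most
$$
C\int_{|x|\le2R}\rho(x)\int_{y_2\le x_2,\ |y|\le2R}\frac{|V(x)|+|V(y)|}{|x-\bar y|^2}\,\rho(y)\,dy\,dx.
$$
The inner integral is bounded, and it is $o(1)$ on every set where $\ell(x)$ is bounded. The term with $y^*$ is similar. Thus, for any fixed $\ell_0$,
$$
|N(\rho;V)|\le C\int_{r\le2R,\ \ell\ge\ell_0}\rho+o(\eta),
$$
where $C$ is independent of $\ell_0$.

Finally, $\chi_1u[\rho]-u[\chi_1\rho]=o(1)$ on the support of $\chi_1$, and $\int\chi_1\rho\le2\eta$. We apply Proposition \ref{core}, rescaled by $\sqrt{2\eta}$, to $\chi_1\rho$. Since $E\ge0$, it gives
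$$
\int_{r\le r_1}\rho\,(U+x)\cdot\nabla F_0-N(\rho;\chi_1^2\nabla F_0)\le-75\int_{r\le r_1}\rho\,\ell+2\eta+o(\eta).
$$
We use \eqref{lyap} for $r\ge r_1$, and choose $\ell_0$ so large that the terms containing $\ell$ absorb the bound for $N(\rho;V)$. This yields \eqref{static}.
\end{proof}

\mysection{Proof of Theorem \ref{main}}\label{secproof}

We first fix the geometry near $x_*$. The self-similar variable is denoted by $X$, and $M$ is the derivative of $U+X$ at $x_*$. By Lemma \ref{flow}, there are affine coordinates $Y$, centered at $x_*$, in which $M$ is within $1/100$ of the identity. Put
$$
B=\{|Y|\le r_*\},\qquad d=(|Y|-r_*)_+,\qquad\chi=\zeta(|Y|/4r_*).
$$
Fix $r_*$ so small that the following hold:
\begin{itemize}
\item $\{|Y|\le8r_*\}\subset Q$;
\item $(U+X)\cdot\nabla d\ge r_*/2$ for $0<d\le r_*$;
\item the field $\chi\,(U+X-M(X-x_*))$ has Lipschitz constant at most $1/100$ in the coordinates $Y$.
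\end{itemize}

Let $\eta$ be small, and let $F_0$ be given by Proposition \ref{weight}. Let $\varphi$ be smooth, odd and nondecreasing, with $\varphi=1$ on $[1,\infty)$. We take
$$
\theta_0(x)=\varphi(n_0x_1)\,\varphi(n_0x_2)\,\zeta(|x|/n_0).
$$
Here $n_0$ is so large that $\theta_0=1$ for $|Y|\le8r_*$ and $\int_Q|\theta_0-1|F_0<\eta$. The solution is odd in each variable, and $0\le\theta\le1$ on $Q$ by the maximum principle.

Let $\gamma\in(0,1)$ and $\nu>0$, and suppose that $T_*>1$. Write
$$
\theta(t,x)=\vartheta(s,X),\qquad X=\frac x{1-t},\qquad s=-\log(1-t).
$$
Then
$$
\vartheta_s+(u+X)\cdot\nabla\vartheta+\nu(s)\Lambda^\gamma\vartheta=0,\qquad u=u[\vartheta],\qquad\nu(s)=\nu e^{-(1-\gamma)s}.
$$
Fix an arbitrary $s_1>0$. We use two more small parameters, $\beta\le\eta$ and $\tau$. The order of choice is $\eta$, $\beta$, $\nu$, $\tau$. Only $\nu$ and $\tau$ depend on $\gamma$, and only $\tau$ depends on $s_1$. Constants $C$ are independent of these parameters and of $s_1$, and $C_\gamma$ may depend on $\gamma$. We write $o(1)$ for quantities which are arbitrarily small after these choices.

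We split off a smooth part of $\vartheta$. Let
$$
d_\tau=\max(d,\tau),\qquad h=c_1\min(d_\tau,r_*),\qquad\zeta_y(z)=\zeta(|z|/h(y)),
$$
where $c_1\|\nabla d\|_{L^\infty}=1/100$. Let $k=\nabla^\perp G$, and let $K(z)=c_\gamma|z|^{-2-\gamma}$ be the kernel of $\Lambda^\gamma$. Define
$$
\mathcal Ne(X)=\text{p.v.}\int(\zeta_yk)(X-y)e(y)\,dy,\qquad
\mathcal Ge(X)=\int\big((1-\zeta_y)K\big)(X-y)e(y)\,dy .
$$
We define $\Theta$ and $e=\vartheta-\Theta$ on $\bR^2$ by $\Theta(0)=1$ and
\begin{equation}\label{Theta}
\begin{gathered}
\Theta_s+\big(M(X-x_*)+\chi v\big)\cdot\nabla\Theta+\nu(s)\Lambda^\gamma\Theta=\nu(s)\chi\,\mathcal Ge,\\
v=u+X-M(X-x_*)-\mathcal Ne .
\end{gathered}
\end{equation}
Since $h\ge c_1\tau$, the operator $\mathcal G$ is smoothing, and $\mathcal N$ is a truncated singular integral plus a smoothing operator. So the usual energy method gives a local solution with $\Theta-1\in W^{2,8}$, which continues as long as this norm is finite. The equation for $e$ is
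\begin{equation}\label{e}
\begin{gathered}
e_s+(u+X)\cdot\nabla e+\nu(s)(\Lambda^\gamma e+\chi\,\mathcal Ge)=-Z\cdot\nabla\Theta,\\
Z=\chi\,\mathcal Ne+(1-\chi)\big(u+X-M(X-x_*)\big).
\end{gathered}
\end{equation}
Near $B$, all nonlocal terms in \eqref{e} other than $u$ act only over the distance $h$. This allows a weight which is singular on $B$.

Let $\Phi(e)=e^2/2\beta$ for $|e|\le\beta$, and $\Phi(e)=|e|-\beta/2$ otherwise. Set
$$
F_1=\zeta(8d/r_*)\,d_\tau^{-10},\qquad F=F_0+F_1,\qquad I(s)=\int_Q\Phi(e)F\,dX .
$$
Then $I(0)<\eta$, and $F$ is comparable to $d_\tau^{-10}$ for $|Y|\le8r_*$. If $|e|\le3$, then $e^2\le6\Phi(e)$. So, as long as $|e|\le3$ and $I\le\eta$,
\begin{equation}\label{small}
\int_{|Y|\le8r_*}e^2h^{-10}\le C\eta,\qquad\int_Q|e|(1+|y|)^{-3}dy=o(1).
\end{equation}

\begin{lemma}\label{smooth}
If $I\le\eta$ on $[0,s_2]\subset[0,s_1]$, then on this interval
$$
\|\Theta-1\|_{L^\infty}+\|\nabla\Theta\|_{L^\infty}+\|\nabla\Theta\|_{W^{1,8}}\le C_\gamma\nu\le\beta/2 .
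$$
\end{lemma}

\begin{proof}
By continuity we may assume that the left side is at most $\beta$. Let $\zeta_*(z)=\zeta(|z|/c_1r_*)$. On the support of $\chi$,
\begin{align*}
v={}&\big[U+X-M(X-x_*)\big]+(\zeta_*k)*(\Theta-1)\\
&+\big[u[\vartheta-1]-(\zeta_*k)*(\vartheta-1)\big]+\int\big((\zeta_*-\zeta_y)k\big)(X-y)e(y)\,dy .
\end{align*}
The second term is $O(\beta)$ in $W^{2,8}$. The third has a smooth kernel, and is $o(1)$ in $C^2$ by \eqref{small}. The $C^2$ norm of the last term is at most $C\int_{d\le r_*}|e|h^{-4}\le C\eta^{1/2}$. In the same way,
$$
\|\chi\,\mathcal Ge\|_{C^2}\le C_\gamma\Big(1+\int_{d\le r_*}|e|h^{-5}\Big)\le C_\gamma .
$$
Hence, in the coordinates $Y$, the field $\chi v$ has Lipschitz constant at most $1/50$ and is bounded in $W^{2,8}$.

The maximum principle gives
$$
\|\Theta-1\|_{L^\infty}\le C_\gamma\int_0^\infty\nu(s)\,ds=\frac{C_\gamma\nu}{1-\gamma}.
$$
This is the essential use of $\gamma<1$.

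Now differentiate \eqref{Theta} in $Y$. The linear drift damps $\|\nabla^j\Theta\|_{L^8}$ at a rate of at least $0.99j-1/4$. The dissipation has the good sign \cite{CC}. Therefore
\begin{align*}
\frac d{ds}\|\nabla\Theta\|_{L^8}&\le-\frac12\|\nabla\Theta\|_{L^8}+C_\gamma\nu,\\
\frac d{ds}\|\nabla^2\Theta\|_{L^8}&\le-\|\nabla^2\Theta\|_{L^8}+C\|\nabla\Theta\|_{L^\infty}+C_\gamma\nu .
\end{align*}
The lemma follows from $\|\nabla\Theta\|_{L^\infty}\le C\|\nabla\Theta\|_{L^8}^{3/4}\|\nabla^2\Theta\|_{L^8}^{1/4}$ and Young's inequality.
\end{proof}

\begin{lemma}\label{rough}
If $I\le\eta$ on $[0,s_2]\subset[0,s_1]$, then $I'\le-7I+4\eta$ on this interval.
\end{lemma}

\begin{proof}
The field $u+X$ is tangent to the axes and has divergence two. So by \eqref{e},
\begin{align*}
I'={}&2I+\int_Q\Phi(e)(u+X)\cdot\nabla(F_0+F_1)\\
&-\nu(s)\int_QF\Phi'(e)(\Lambda^\gamma e+\chi\,\mathcal Ge)-\int_QF\Phi'(e)Z\cdot\nabla\Theta .
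\end{align*}
By Lemma \ref{smooth} we have $-1-\beta\le e\le\beta$ on $Q$. Put $\rho=(-e-\beta)_+$ and $l=e+\rho$. On $Q$ we have $0\le\rho\le1$, $|l|\le\beta$ and
\begin{equation}\label{split}
\Phi(e)=\rho+\Phi(l),\qquad l^2+\Phi(l)^2\le3\beta\,\Phi(e).
\end{equation}
We abbreviate
$$
I_1=\int_{\tau<d\le r_*}\Phi(e)\,d^{-11}\le C\int_{d>\tau}\Phi(e)\Big(F_0+\frac{F_1}d\Big).
$$

\emph{Transport of $F_0$.}
On $Q$ we have $\vartheta=1-\rho+O(\beta)$ and $\Phi(e)=\rho+O(\beta)$. Also $\int_B\rho\le\tau^{10}\eta$. By \eqref{L2} and Proposition \ref{weight},
$$
\int_Q\Phi(e)(u+X)\cdot\nabla F_0\le-10\int_Q\Phi(e)F_0+3\eta+C\beta+C\tau^{10}.
$$

\emph{Transport of $F_1$.}
For $d>\tau$, the choice of $r_*$ gives
$$
(U+X)\cdot\nabla F_1\le-\frac{5r_*}dF_1\le-\Big(20+\frac{2r_*}d\Big)F_1 .
$$
For $d<\tau$ we have $\nabla F_1=0$. We show that $u-U=u[\Theta-1]+u[e]$ contributes only $o(1)I_1$. Since $|\nabla F_1|\le Cd^{-11}$, any velocity of size $o(1)$ on the support of $F_1$ is harmless.

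The velocity $u[\Theta-1]$ is $O(\beta)$ there. In $u[e](X)$, the sources with $|X-y|\le\sqrt\tau$ give $O(\sqrt\tau\,\|\nabla e\|_{L^\infty})$. This is $o(1)$, because $\nabla\vartheta$ is bounded on $[0,s_1]$. For $h(X)\le R\le c_1r_*$, \eqref{small} gives
$$
R^{-2}\int_{|X-y|\le R}|e|\,dy\le C\eta^{1/2}R^4 .
$$
Sum this over dyadic $R$, and use \eqref{small} for the larger distances. The sources with $|X-y|\ge\max(h(X),\sqrt\tau)$ then also give $o(1)$. It remains to consider
$$
\mathcal Te(X)=\int_{\sqrt\tau<|X-y|<h(X)}k(X-y)e(y)\,dy .
$$
For the pairs $X,y$ occurring here, $d(X)$ and $d(y)$ are comparable and larger than $\tau$. The maximal truncated singular integral is bounded on $L^2$. We use this on balls of radius comparable to $h$, with bounded overlap. It follows that $\mathcal T$ is bounded on $L^2$ with the weight $d^{-11}$. Now
$$
\Phi(e)\mathcal Te=-\rho\,\mathcal T\rho+\rho\,\mathcal Tl+\Phi(l)\mathcal Te .
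$$
By \eqref{split} and the Cauchy--Schwarz inequality, the last two terms contribute at most $C\beta^{1/2}I_1$.

In the first term we symmetrize, using that $k$ is odd and $|\nabla^2F_1|\le Cd^{-12}$. The truncations at $h(X)$ and at $h(y)$ differ only where $|X-y|$ is comparable to $d$. So this term contributes at most
$$
C\int_{\tau<d\le r_*}\rho(X)\,d^{-12}\int_{|X-y|\le2h(X)}\frac{\rho(y)}{|X-y|}\,dy\,dX .
$$
The inner integral is at most $C(\eta d^{10})^{1/2}$, since $0\le\rho\le1$ and $I\le\eta$. Hence the contribution is at most $C\eta^{1/2}I_1$.

\emph{Dissipation.}
By convexity, $\Phi'(e)\Lambda^\gamma e\ge\Lambda^\gamma\Phi(e)$. The function $F_01_Q$ is integrable and of bounded variation, so $\Lambda^\gamma(F_01_Q)\in L^1$. Also $\chi\,\mathcal Ge$ is bounded. So the part with $F_0$ contributes at most $C_\gamma\nu$.

On the support of $F_1$ we have $\chi=1$, and convexity gives
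$$
\Phi'(e)(\Lambda^\gamma e+\mathcal Ge)(X)\ge\int\big(\Phi(e(X))-\zeta_y(X-y)\Phi(e(y))\big)K(X-y)\,dy .
$$
Multiply by $F_1(X)$ and integrate. The right side becomes
$$
\int\Phi(e(y))\int\big(F_1(y)-\zeta_y(X-y)F_1(X)\big)K(X-y)\,dX\,dy .
$$
If $d(y)\le\tau$, then $F_1$ is maximal at $y$, and the inner integral is at least $C_\gamma^{-1}\tau^{-\gamma}F_1(y)$. If $\tau<d(y)\le r_*$, the inner integral is at least $-C_\gamma d(y)^{-11}$, by the Lipschitz bound for $F_1$. If $d(y)>r_*$, it vanishes. We take $\tau$ so small that $\nu(s_1)\tau^{-\gamma}\ge20C_\gamma$. Then the dissipation contributes at most
$$
-20\int_{d\le\tau}\Phi(e)F_1+C_\gamma\nu(1+I_1).
$$

\emph{The source.}
Where $\chi<1$ we have $F=F_0$. So the second part of $Z$ contributes at most $C\beta$, by \eqref{L2} and Lemma \ref{smooth}. The operator $\mathcal N$ is the adjoint of a variable smooth truncation of a singular integral. As above, it is bounded on $L^2$ with the weight $F$ near the support of $\chi$. Since $\Phi'(e)^2\le2\Phi(e)/\beta$ and $|\nabla\Theta|\le\beta$, the first part of $Z$ contributes at most $C\beta^{1/2}I$.

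We add these estimates. The terms $o(1)I_1$ are absorbed by the negative terms containing $F_0$ and $F_1/d$. We arrive at
$$
I'\le-7I+3\eta+C\beta+C_\gamma\nu+C\tau^{10},
$$
which proves the lemma.
\end{proof}

We can now finish the proof. By Lemmas \ref{smooth} and \ref{rough} and a continuity argument, $\Theta$ exists and $I\le\eta$ on all of $[0,s_1]$. In particular,
$$
\Theta\ge\frac34,\qquad\int_B|\vartheta-\Theta|^2\le6\eta\,\tau^{10}.
$$
The function $\vartheta$ does not depend on $\tau$. Letting $\tau\to0$, we get $\vartheta\ge3/4$ on $[0,s_1]\times B$. Since $s_1$ is arbitrary,
$$
\theta\big(t,(1-t)x_*\big)\ge\frac34\qquad\text{for all }t<1 .
$$
On the other hand, $\theta(t,0)=0$ by symmetry. So $\theta$ is not continuous at $(1,0)$, which contradicts $T_*>1$. The only restriction on $\nu>0$ was a smallness condition depending on $\gamma$.

It remains to treat $\nu=0$. Suppose that the inviscid solution is smooth on $[0,1]$, and compare it with the solution for $\gamma=1/2$ and small $\nu>0$. By the standard energy estimate, the $H^3$ norm $y(t)$ of their difference satisfies $y'\le C(y+y^2+\nu)$ and $y(0)=0$. So the viscous solution is smooth on $[0,1]$ for small $\nu$, which we have just excluded. Theorem \ref{main} is proved. \qed

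\end{document}
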